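# Exponential Mixing in the System of Two Falling Balls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two point masses which fall along a vertical half-line and collide elastically with each other and with the floor. Whenever the lower mass is the heavier, we show that the flow mixes exponentially for Hölder observables, and that correlations for the map between floor collisions decay as $\mathcal O(1/N^2)$. Rates of mixing were previously known only for a restricted range of masses, and no exponential rate was known for any. The return map between ball collisions is a composition of two orthogonal shears. We prove a growth lemma for it by controlling the spacing of its singularities, without bounding their number.

## 1 Introduction

A flow $\Phi_t$ preserving a probability measure $\lambda$ is *mixing* if the correlation function
$$C_t(f,g)=\int f\,(g\circ\Phi_t)\,d\lambda-\int f\,d\lambda\int g\,d\lambda$$
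tends to zero for all $f,g\in L^2$. For Hölder observables one can ask whether it does so at an exponential or a polynomial rate. The same definitions apply to maps.

For hyperbolic maps with singularities, rates are usually obtained from a Young tower [You98, You99]. The main step is to show that unstable curves are stretched faster than they are cut [Che99, CZ05]. In the formulation of Chernov and Zhang [CZ09], one seeks $q\in(0,1]$ such that
$$\sum_i\left(\frac{|W|}{|T^NW_i|}\right)^q\frac{|W_i|}{|W|}<1 \tag{1}$$
uniformly over short unstable curves $W$, where $W_i$ are the pieces on which $T^N$ is smooth.

Myers Hill, Sturman and Wilson [MSW23] applied this to a composition of orthogonal tent shears. They gather the long parabolic stretches of an orbit into single steps of a return map. They then verify (1) for an iterate of that map, with $q<1$, by using the actual lengths of the pieces. We carry this idea over to a mechanical system.

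Two point masses $m$ and $1-m$, at heights $0\le X_1\le X_2$, fall with unit acceleration. They collide elastically with each other, and the lower one bounces on the floor. Write $v_1,v_2$ for the velocities and fix the total energy at $1/2$. Let $\Phi_t$ be the flow and $\lambda$ the normalised Liouville measure. The *floor map* $P$ sends the velocities just after a floor collision to those just after the next one.

This is the two-ball case of Wojtkowski's falling balls [Woj90], and a symmetry reduction of the wedge billiard of Lehtihet and Miller [LM86]. It is integrable for $m=1/2$ and has a linearly stable periodic orbit for $m<1/2$ [CW91]. For $m>1/2$ it is hyperbolic [Woj90] and ergodic [LW95].

Much less is known about rates. Bálint, Borbély and Némedy Varga [BBN12] showed that, for an open set of $m$, correlations for $P$ decay as $N^{-2}$ up to logarithmic factors. Bálint and Némedy Varga [BN16] showed that the flow mixes faster than any polynomial for almost every $m$ in an interval. To our knowledge these are the best results to date. Exponential mixing is known for certain piecewise hyperbolic contact flows with bounded derivatives [BL12] and for finite horizon Sinai billiards [BDL18]; see [DL26] for a recent survey. Neither result covers falling balls. Our main theorem is as follows.

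**Theorem 1.** *Let $1/2<m<1$ and $0<\eta\le1$. There are $C,c>0$ such that*
$$|C_t(f,g)|\le Ce^{-ct}\|f\|_{C^\eta}\|g\|_{C^\eta}\qquad(t\ge0)$$
*for all $\eta$-Hölder functions $f,g$ of $(X_1,X_2,v_1,v_2)$.*

The same construction extends the result of [BBN12] to every hyperbolic mass ratio and removes the logarithms.

**Theorem 2.** *Let $1/2<m<1$. Correlations of Hölder observables for $P$ decay as $\mathcal O(1/N^2)$, and such observables satisfy the central limit theorem.*

Section 2 states the results we quote. Section 3 describes the return map and its hyperbolicity. Section 4 proves (1) for all $m>1/2$ and all small $q$, and section 5 builds a Young tower. Theorems 1 and 2 are proved in sections 6 and 7, and section 8 contains some closing comments.

## 2 Some results from the literature

The only dynamical property of falling balls that we quote is ergodicity.

**Theorem 3** (Liverani and Wojtkowski [LW95]). *For $m>1/2$ the flow is ergodic, and so is every power of $P$.*

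The statement about powers holds because their local ergodic theorem applies to every iterate. It is used only for Theorem 2.

Let $Y$ be a bounded metric space with a finite measure. A map $F:Y\to Y$ is *Gibbs–Markov* if it has countably many inverse branches $\psi_i:Y\to Y_i$, the $Y_i$ partition $Y$ mod 0, the $\psi_i$ contract uniformly, and the logarithms of their Jacobians $|\psi_i'|$ are uniformly Lipschitz. Such a map has an exact invariant probability $\nu$ whose density is Lipschitz and bounded away from zero; see [AD01].

**Theorem 4** (Young [You98, You99]; for the invertible case see [MT14, BMT21]). *Let $P$ be a probability preserving map of a bounded metric space, with all powers ergodic. Suppose we are given a subset $Y$, disjoint leaves $\gamma_x\ni x$ for $x\in Y$, a Gibbs–Markov map $F$ of $Y$, and a return time $\tau$ constant on branches, such that $P^{\tau(x)}\gamma_x\subset\gamma_{Fx}$. Suppose that the resulting tower measure projects to the invariant measure of $P$, and that for some $\vartheta<1$*
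$$\operatorname{dist}(P^lx,P^ly)\le C\vartheta^{j}\quad(y\in\gamma_x),\qquad \operatorname{dist}(P^lx,P^lx')\le C\vartheta^{k-j}\quad(x'\in Y).$$
*Here $j$ counts the returns of $x$ up to time $l$, and $k$ is the number of initial branches shared by $x$ and $x'$. If $\nu(\tau>N)=\mathcal O(N^{-3})$, then Hölder observables have correlations $\mathcal O(N^{-2})$ and satisfy the central limit theorem.*

From now on $m\in(1/2,1)$ is fixed. The letters $C,c$ denote positive constants which may change from line to line. The plane carries the maximum norm.

## 3 Hyperbolicity

### 3.1 The return map

Put
$$e=\tfrac12v_1^2+X_1,\qquad z=v_2-v_1,\qquad \bar v=mv_1+(1-m)v_2,\qquad \beta=(1-m)(2m-1)>0.$$
These are essentially Wojtkowski's coordinates. Let $u=\sqrt{2e}$, and define $a\ge0$ by $mu^2+(1-m)a^2=1$. Thus $u$ and $a$ are the speeds at which the two balls would reach the floor. The Liouville measure is proportional to $de\,dz\,d\bar v$.

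Between collisions $e$ and $z$ are constant and $\bar v$ decreases at unit rate. A floor collision fixes $e$, subtracts $2u$ from $z$, and adds $2mu$ to $\bar v$. When $X_1=X_2$ we have
$$e=\tfrac12-(1-m)\bar vz-\tfrac12\beta z^2. \tag{2}$$
A ball collision fixes $\bar v$ and reverses $z$, so it replaces $e$ by $1-e-\beta z^2$. The states just after a ball collision fill the region
$$M=\{(e,z):|a-u|<z<a+u\}.$$
This region is preserved by $(e,z)\mapsto(1-e-\beta z^2,z)$, and its boundary corresponds to ball collisions at height zero.

Start from $(e,z)\in M$. The $k$-th floor collision precedes the next ball collision exactly when $z-(2k-1)u$, the velocity of the upper ball at that moment, exceeds $-a$. Hence the number of floor collisions and the return map are
$$n=\Big\lfloor\frac{z+a}{2u}+\frac12\Big\rfloor\ge1,\qquad w=2nu-z,\qquad T(e,z)=(1-e-\beta w^2,\;w). \tag{3}$$
Up to reflections, $T$ is a vertical shear followed by a horizontal one. It preserves the normalised area $\mu$ on $M$ and is ergodic by Theorem 3. If $u\le1/2$ then $z,w\ge a-u\ge1/2$. So in all cases
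$$1\le z+w=2nu\le C. \tag{4}$$

Put $r=2mnu=m(z+w)$ and $r_k=\sum_{j<k}r\circ T^j$. Following $\bar v$ along an orbit shows that the time between ball collisions is $r+\bar v-\bar v\circ T$. Therefore
$$\Psi(x,t)=\Phi_{t+\bar v(x)}(x)$$
identifies $\Phi_t$ with the suspension of $T$ under the roof $r$, which is bounded above and below. A direct calculation from (3) gives
$$dr=\alpha-T^*\alpha,\qquad\alpha=m\big(z\,de+(1-2e)\,dz\big),\qquad d\alpha=3m\,dz\wedge de. \tag{5}$$

Let $\mathcal S_n$ be the increasing curve $z=(2n-1)u-a$. Let $\Pi_n$ be the open region between $\mathcal S_n$ and $\mathcal S_{n+1}$ in the strip $0<e<1/(2m)$. On $M\cap\Pi_n$ the map $T$ equals the smooth map $T_n$ given by (3) with $n$ fixed. We call $n(x),n(Tx),\dots$ the *symbols* of $x$. For $n\ge2$ the set $\mathcal S_n\cap\overline M$ lies in $\{u\le a,\ z\ge u\}$, and both $T_{n-1}$ and $T_n$ map it into $\partial M$.

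For $x\in\Pi_n$ let $d(x)$ be the distance from $x$ to the complement of $\Pi_n$, and put $d=0$ elsewhere. This function is 1-Lipschitz. We split $\partial M$ into
$$\partial^+=\{z=a\pm u,\ u\le a\},\qquad\partial^-=\{z=u\pm a,\ u\ge a\}.$$

**Lemma 1.** *(a) $T_1(\partial^-)\subset\partial^+$. (b) If $x\in\overline M$ and $d(x),d(Tx)>0$, then $T^2x\notin\partial M$.*

*Proof.* (a) At a point of $\partial^-$ both balls are at the floor and $v_1=-u$. After the floor collision the velocities are $(u,v)$ with $|v|=a\le u$. The ball collision which follows produces $v_1',v_2'$ with
$$v_2'-v_1'=u-v\ge0,\qquad v_2'+v_1'=(4m-1)u+(3-4m)v>0,$$
since $|3-4m|<4m-1$. Thus $|v_1'|\le v_2'$, which describes $\partial^+$.

(b) If $d(y)>0$ then $|w-a|<u$ at $y$. So $Ty\in\partial M$ forces $w=u-a$ and $u>a$, whence $n=1$ and $y\in\partial^-$. Suppose $T^2x\in\partial M$. Taking $y=Tx$ gives $Tx\in\partial M$, with $u>a$ at $Tx$. Taking $y=x$ then gives $x\in\partial^-$, which contradicts (a). ∎

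### 3.2 Unstable curves

The derivative of $T$ sends $(de,dz)=(-s,1)$ to $-J\cdot(-s',1)$, where
$$J=1+\frac{2ns}{u},\qquad s'=2\beta w+\frac sJ. \tag{6}$$
An *unstable curve* is a $C^2$ graph $e=e(z)$ in $M$ whose slope $s=-de/dz$ satisfies
$$\max(2\beta z,s_-)\le s\le s_+,\qquad|ds/dz|\le K_*.$$
Here $s_+=1+2\beta\sup_Mz$, and $s_-,K_*>0$ are fixed in the next proof. Lengths $|\cdot|$ on unstable curves are measured by $dz$. The segments in $M$ of the lines $e+s_+z=p$ are unstable curves, which we call *straight*.

For a word $\omega$ of $k$ symbols, let $W_\omega$ be the set of points of $W$ whose symbols begin with $\omega$. Write $J_k=\prod_{j<k}J\circ T^j$.

**Lemma 2.** *If $W$ is an unstable curve, then $W_\omega$ is an interval and $T^kW_\omega$ is an unstable curve, unless they are empty. We have $J\asymp n^2\asymp1/e$ and $J\ge\Lambda$ for some $\Lambda>1$. On $W_\omega$, the function $\log J_k$ is $C$-Lipschitz with respect to $z\circ T^k$.*

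*Proof.* The function $(z+a)/(2u)$ is monotone along $W$, which gives the interval property.

Clearly $s'\ge2\beta w$, and $s'\le s_+$ because $s/J\le u/2\le1$. If $w\ge1/2$ then $s'\ge\beta$. Otherwise $z\ge1/2$ and $u\ge1/2$, so $s\ge\beta$ and $2n/u\le C$. Hence $s'\ge(1/s+2n/u)^{-1}\ge c$. This fixes $s_-$, and the bounds on $J$ follow from (4).

Differentiating (6), and using $du/dz=-s/u$ and $J\ge2ns/u$, gives
$$\Big|\frac{ds'}{dw}\Big|\le2\beta+1+\Lambda^{-3}\Big|\frac{ds}{dz}\Big|,\qquad\Big|\frac{d\log J}{dw}\Big|\le\frac1{s_-}\Big|\frac{ds}{dz}\Big|+\frac1{2nu}.$$
The first inequality fixes $K_*$. The second, summed along the orbit, gives the distortion bound. ∎

The region $\Pi_n$ contains every axis-parallel rectangle whose upper left and lower right corners it contains. This has two consequences for an unstable curve $W$.

* **(D1)** The set $W\cap\Pi_n\cap\{d\ge\varepsilon\}$ is an interval.
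* **(D2)** Points of $W\cap\Pi_n$ with $d<\varepsilon$ lie within $C\varepsilon$ of an end of $W\cap\Pi_n$.

### 3.3 Stable leaves

Suppose a vector at $Tx$ has $de'\,dz'\ge0$. Then its preimage has $de\,dz\ge0$, and
$$|de|=|de'|+2\beta w|dz'|,\qquad|dz|=|dz'|+\frac{2n}u|de|\ge(1+c\,w)|dz'|. \tag{7}$$
By (4), two consecutive values of $w$ sum to at least 1. So a vector whose $k$-th image has $de\,dz\ge0$ contracts, up to time $k$, at a uniform rate $\theta_0\in(\Lambda^{-1},1)$. Fix $\theta<1$ with $\theta^2>\theta_0$, and put
$$G_\delta=\{x\in M:d(T^kx)\ge\delta\theta^k\text{ for all }k\ge0\}.$$

**Lemma 3.** *Let $x\in G_\delta$ be at distance at least $\delta$ from $\partial M$. There is a nondecreasing Lipschitz graph $\gamma_x$ over $|z-z(x)|\le c\delta$, passing through $x$, such that*
$$|T^kx-T^ky|\le C\theta_0^k|x-y|\le\tfrac12\delta\theta^k\qquad(y\in\gamma_x,\ k\ge0).$$
*Every point of $M$ in this range of $z$ which has the same symbols as $x$ lies on $\gamma_x$.*

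*Proof.* Consider the curve through $x$ on which $e\circ T^k$ is constant. By (7) it is a nondecreasing 1-Lipschitz graph, and it satisfies the displayed bound up to time $k$. It therefore meets no singularity, and extends over the whole range. Take a uniform limit along a subsequence $k\to\infty$.

For the last claim, take distinct points with the same symbols and suppose $\Delta e\,\Delta z\le0$. By (3) this inequality persists, with
$$|\Delta z'|\ge|\Delta z|+c|\Delta e|,\qquad|\Delta e'|>|\Delta e|.$$
Then $\Delta z$ grows without bound, which is impossible. In particular, points with the same symbols and the same $z$ coincide. ∎

We call $\gamma_x$ the *leaf* of $x$. Let $\operatorname{sep}(x,y)$ be the number of initial symbols shared by $x$ and $y$.

**Lemma 4.** *There is $\vartheta\in(\theta,1)$ with the following property. Let $W,W'$ be unstable curves. Let $E\subset W$ consist of points as in Lemma 3 whose leaves meet $W'$, at $h(x)$. Put*
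$$H(x)=\prod_{j\ge0}\frac{J(T^jx)}{J(T^jhx)},$$
*with $J$ computed along the images of $W$ and $W'$. Then $|\log H|\le C$ and $|\log H(x)-\log H(y)|\le C\vartheta^{\operatorname{sep}(x,y)}$. For distinct $x,y\in E$, let $k(x,y)$ be the first time $k$ at which $|T^kx-T^ky|\ge\frac12\delta\theta^{2k}$. Then*
$$\frac{z(hy)-z(hx)}{z(y)-z(x)}=H(x)\exp\mathcal O\big(\vartheta^{k(x,y)}\big). \tag{8}$$
*In particular the holonomy $h$ is bi-Lipschitz, with Jacobian $H$.*

*Proof.* Compare the orbits of $x$ and $hx$. By (4), (6) and $u=(z+w)/(2n)$,
$$|\Delta s'|\le\Lambda^{-2}|\Delta s|+C(|\Delta z|+|\Delta w|),\qquad|\Delta\log J|\le C(|\Delta s|+|\Delta z|+|\Delta w|).$$
So the $j$-th factor of $H$ is $\exp\mathcal O(\theta_0^j)$. To compare $H(x)$ with $H(y)$, use this for $j\ge\operatorname{sep}(x,y)/2$. For smaller $j$, use Lemma 2 along $W$ and along $W'$.

Put $k=k(x,y)$. The points $x,y,hx,hy$ share their first $k$ symbols. If $k\ge1$, the last of these steps has $J\le C/e\le C\delta^{-1}\theta^{-k}$. Hence
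$$c\delta\theta^{2k}\le|z(T^kx)-z(T^ky)|\le C\theta^k.$$
Replacing $x,y$ by $hx,hy$ changes this difference by a relative amount $\mathcal O((\theta_0/\theta^2)^k)$. That amount is less than $1/2$ if the constant $c$ in Lemma 3 is small. Pulling both differences back by Lemma 2 gives (8). ∎

## 4 Growth of unstable curves

### 4.1 Spacing of the singularities

Fix integers $N,L$. A point $x$ of an unstable curve is a *cut point* if, for some $k<N$, its first $k$ symbols are at most $L$ and $T^kx\in\mathcal S_2\cup\dots\cup\mathcal S_{L+1}$. A short curve may have many cut points. The next lemma shows that every cut is flanked by gaps comparable to the spread of all later cuts. It is essential that $K$ does not depend on $N$ or $L$.

**Lemma 5.** *There is $K$ such that the following holds for all $N,L$ and all sufficiently short unstable curves $W$. Suppose $W$ meets $\mathcal S_n$ at $y$, where $2\le n\le L+1$. If $y',y''\ne y$ are cut points on the same side of $y$, then $|y-y''|\le K|y-y'|$.*

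*Proof.* Fix $N,L$ and consider a sequence of such configurations with $|W|\to0$. It suffices to bound the ratio, along a subsequence, by a constant depending only on $m$. We may assume that the curves converge to a point. We may also assume that the words and singularity curves which define $y,y',y''$ are fixed.

Apply the branch of $T$ belonging to the side of $y'$ and $y''$. It sends $y$ into $\partial M$. Passing to a subsequence, there are two cases.

1. The images of $y$ lie on one of the curves $z=a\pm u$, and their limit has $u\le a$.
2. The images lie in $\partial^-$, and their limit is not the point $u=a$, $z=2$.

In the second case the limit lies on no $\mathcal S_j$ with $j\ge2$. So the next symbol is 1 and no cut occurs at that step. By Lemma 1(a), one more iterate brings us to the first case. These iterates change the ratio by a bounded factor, by Lemma 2. We keep the names $y,y',y''$ for the images, and call their common limit $x_*$.

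Put $\rho=m/(1-m)$, so that $da/de=-\rho/a$. At $x_*$ we have $u>0$, since a further cut with bounded symbols occurs. The curve $z=a\pm u$ carrying $y$ has slope $\kappa_0=dz/de$ at $x_*$ satisfying
$$-1-\rho\le u\kappa_0\le1.$$

The point $y'$ lies on a fixed smooth curve through $x_*$, namely some $\mathcal S_j$ with $j\ge2$, or its preimage under a fixed sequence of branches. The slope of $\mathcal S_j$ is $(2j-1)/u+\rho/a$. By (7), pulling back changes a slope $\kappa'>0$ into $2n/u+(2\beta w+1/\kappa')^{-1}$. So the slope $\kappa$ of this curve at $x_*$ is finite and satisfies
$$u\kappa\ge2.$$

Let $t_0=e(y)-e(x_*)$ and $t=e(y')-e(y)$. The chord from $y$ to $y'$ has slope $-\sigma$ with $0<\sigma\le1/s_-$. Computing $z(y')-z(x_*)$ in two ways gives
$$(\kappa_0+o(1))t_0-\sigma t=(\kappa+o(1))(t_0+t).$$
Hence
$$t=-\frac{\kappa-\kappa_0+o(1)}{\kappa+\sigma+o(1)}\,t_0.$$
By the bounds on $u\kappa_0$, $u\kappa$ and $u\sigma$, the fraction lies between two positive constants depending only on $m$. The same holds for $y''$, with the same $t_0$. Thus $|y-y'|\asymp|t_0|\asymp|y-y''|$. ∎

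### 4.2 Growth lemma

For $0<q<1$ put
$$Z_k(W)=\sum_{\omega}|W_\omega|\,|T^kW_\omega|^{-q},$$
where the sum is over words of length $k$. The left side of (1) is $Z_N(W)/|W|^{1-q}$.

**Proposition 1.** *For every sufficiently small $q>0$ there are $C$ and $\gamma<1$ such that*
$$Z_k(W)\le C\big(\gamma^k|W|^{1-q}+|W|\big)$$
*for all unstable curves $W$ and all $k\ge0$.*

*Proof.* Fix $N,L$ and let $W$ be very short. Follow it for $N$ steps, halting a piece as soon as it has a symbol above $L$. The images of the other pieces remain short, so each is cut at most once per step. The pieces therefore form a finite binary tree.

For a piece $V$, let $I(V)$ be the convex hull in $W$ of the cut points interior to $V$. Let $\Sigma(V)$ be the sum of $|U|^{1-q}$ over the intervals $U$ between consecutive such points. Suppose the next cut $y$ divides $V$ into $V^-$ and $V^+$. Lemmas 2 and 5 give $|I(V^\pm)|\le K'\operatorname{dist}(y,I(V^\pm))$ whenever $I(V^\pm)$ is nonempty, with $K'$ independent of $N,L$. Consequently
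$$|I(V^-)|+|I(V^+)|\le\frac{K'}{K'+1}|I(V)|,\qquad\Sigma(V)\le2|I(V)|^{1-q}+\Sigma(V^-)+\Sigma(V^+).$$
For small $q$ the number $\gamma_0=2^q\big(K'/(K'+1)\big)^{1-q}$ is less than 1. By concavity and induction from the ends of the tree,
$$\Sigma(V)\le\frac2{1-\gamma_0}|I(V)|^{1-q}.$$
Adding the two end intervals of $W$, we find that words with all symbols at most $L$ contribute at most $C\Lambda^{-qN}|W|^{1-q}$ to $Z_N(W)$. Here $C$ is independent of $N,L$.

For the remaining words let $J_\omega=\inf_{W_\omega}J_N\ge c^N\prod n_j^2$. By Hölder's inequality they contribute at most
$$|W|^{1-q}\Big(\sum J_\omega^{-1}\Big)^q\le|W|^{1-q}(NC^N/L)^q.$$

Given $\varepsilon>0$, we choose $N$ and then $L$ so that $Z_N(W)\le\varepsilon|W|^{1-q}$ for all short $W$. This is (1). Subdividing longer curves gives $Z_N(W)\le\varepsilon|W|^{1-q}+C|W|$ for all $W$. If $\varepsilon$ is small compared with the distortion constant, it follows that
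$$Z_{k+N}(W)\le\tfrac12Z_k(W)+C|W|.$$
Finally, Hölder's inequality applied to all words gives $Z_k(W)\le C^k|W|^{1-q}$, which covers $k<N$. ∎

For $x\in W_\omega$ let $D_k(x)$ be the distance from $T^kx$ to the ends of $T^kW_\omega$. Proposition 1 and bounded distortion give
$$|\{x\in W:D_k(x)<\varepsilon\}|\le C\varepsilon^q|W|^{1-q}. \tag{9}$$
Suppose $d(T^kx)<\varepsilon$. If $e(T^kx)<\sqrt\varepsilon$ then $D_k(x)\le C\sqrt\varepsilon$. Otherwise (D2) and $J\asymp1/e$ give $D_{k+1}(x)\le C\sqrt\varepsilon$. Therefore
$$|\{x\in W:d(T^kx)<\varepsilon\}|\le C\varepsilon^{q/2}|W|^{1-q}. \tag{10}$$
Integrating over straight curves gives $\mu(d<\varepsilon)\le C\varepsilon^{q/2}$.

## 5 A Young tower for the return map

We follow the constructions of Young [You98] and Chernov [Che99]. We give the details because $\partial M$ is not uniformly transverse to unstable curves, so the hypotheses of [CZ09] do not hold as stated.

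### 5.1 The base

Let $B_\delta=\{x:d(T^{-j}x)\ge\delta\theta^j\text{ for all }j\ge1\}$. Fix $\delta$ so small that the points of $G_\delta\cap B_\delta$ at distance at least $2\delta$ from $\partial M$ have positive area. Choose $x_0$ in the support of area restricted to this set.

Take constants $1\ll K_0\ll K_1$, and then $\ell_0$ with $K_1\ell_0\ll\delta$. By Fubini's theorem there is a closed straight curve $W_0$, within distance $\ell_0$ of $x_0$, such that the compact set
$$Y=W_0\cap G_\delta$$
has positive length. From now on the leaves $\gamma_x$, $x\in Y$, are restricted to $|z-z(x)|\le K_1\ell_0$. Constants may depend on these choices.

An unstable curve is *crossing* if it has a point within $\ell_0$ of $x_0$ and extends by exactly $K_0\ell_0$ to each side of that point. A crossing curve meets every leaf $\gamma_x$, $x\in Y$.

**Lemma 6.** *For small $q>0$, the gaps $U$ of $Y$ in $W_0$ satisfy $\sum|U|^{1-q}<\infty$.*

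*Proof.* Consider the gaps whose endpoints first have different symbols at time $k$. By (D1), their points satisfy the conditions defining $G_\delta$ at all times before $k$. They must fail a later one. By (10), applied with a fixed exponent, these gaps satisfy $\sum|U|\le Ce^{-ck}$.

Such a gap is determined by the common word $n_0\dots n_{k-1}$ and the smaller of the two next symbols, $n_k$. Its length is at most $C^{k+1}\prod_{j\le k}n_j^{-2}$. So these gaps also satisfy $\sum|U|^{3/4}\le C^{k+1}$. Hölder's inequality bounds $\sum|U|^{1-q}$ by $(Ce^{-ck})^{1-4q}C^{4q(k+1)}$, which is summable in $k$ for small $q$. ∎

Fix $q$ for which both Proposition 1 and Lemma 6 hold.

**Lemma 7.** *For each $\varepsilon_0>0$ there are $N_1,d_0>0$ with the following property. Every unstable curve $W$ with $|W|\ge\varepsilon_0$ has a subcurve $W'$ such that, for some $k\le N_1$, the curve $T^kW'$ is crossing and $d\circ T^j\ge d_0$ on $W'$ for all $j<k$.*

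*Proof.* Constants in this proof may depend on $\varepsilon_0$. By (10), the middle half of $W$ contains a point $x$ with $d(x),d(Tx)\ge c$. By Lemma 1(b) and compactness, $T^2x$ is at distance at least $c$ from $\partial M$. Replacing $W$ by the second image of a neighbourhood of $x$, we may assume that $|W|\ge c$ and $\operatorname{dist}(W,\partial M)\ge c$.

By (10), for some $\delta_1\ge c$ the set $G_{\delta_1}$ occupies at least half of the middle half of $W$. Apply Lemma 4 between a short subcurve on which this proportion persists and the nearby straight curves. It shows that the leaves through these points cover an area at least $c$.

Let $A$ be the set of points of $B_\delta$ within $\ell_0/2$ of $x_0$. It has positive area. Given $N_0$, ergodicity provides $N_1$ such that the points which avoid $A$ at all times in $[N_0,N_1]$ have area less than $c$. Hence there are $x\in G_{\delta_1}$ in the middle half of $W$, a point $y$ on its leaf, and $k\in[N_0,N_1]$ with $T^ky\in A$.

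By Lemma 3, $|T^jx-T^jy|\le d(T^jx)/2$. Therefore
$$d(T^jx)\ge\tfrac12d(T^jy)\ge\tfrac12\delta\theta^{k-j}\qquad(j<k).$$
For large $N_0$, the point $T^kx$ is within $\ell_0$ of $x_0$.

Now enlarge a subcurve about $x$. As long as its $k$-th image extends at most $K_0\ell_0$ to each side, its $j$-th image has diameter at most $CK_0\ell_0\Lambda^{j-k}<\frac14\delta\theta^{k-j}$. So it meets no singularity. For large $N_0$ it does not reach an end of $W$ either. It can thus be enlarged until its image is crossing, and $d\circ T^j\ge\frac14\delta\theta^{N_1}$ on it. ∎

### 5.2 Return times

**Proposition 2.** *There is a countable partition mod 0 of $Y$ into sets $Y_i$, with integers $R_i$, such that:*

1. *the points of $Y_i$ share their first $R_i$ symbols, and $T^{R_i}Y_i=h_i(Y)$, where $h_i$ is the holonomy to a crossing curve;*
2. *the function $R$ equal to $R_i$ on $Y_i$ satisfies $|\{R>t\}|\le Ce^{-ct}$.*

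*Moreover $\min R_i$ may be taken as large as we wish.*

*Proof.* At time $t$ we keep a family of disjoint intervals $U\subset W_0$. The points of each share their first $t$ symbols and satisfy $d\circ T^j\ge\delta\theta^j$ for $j<t$. Put
$$A=\sum|U|,\qquad Z=\sum|U|\,|T^tU|^{-q}.$$
We alternate two operations.

*Advancing.* Increase $t$ by $N_2$, subdivide according to the new symbols, and discard the points which violate the new conditions on $d$. No point of $Y$ is discarded, apart from a null set. By (D1), discarding only shortens intervals, and since $q<1$ this increases $Z$ by at most a distortion constant. By Proposition 1, the new value of $Z$ is at most $C_0(\gamma^{N_2}Z+A)$, with $C_0$ independent of $N_2$. Fix $\varepsilon_0$ with $8C_0\varepsilon_0^q\le1$.

*Returning.* For each $U$ with $|T^tU|\ge\varepsilon_0$, apply Lemma 7 to $T^tU$. This gives $k$ and a holonomy $h$ to a crossing curve. Declare $U\cap T^{-(t+k)}h(Y)$ to be a new set $Y_i$, with $R_i=t+k$. Replace $U$ by the components of $U\setminus Y_i$.

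The set $Y_i$ occupies a proportion at least $c_1>0$ of $U$, because $J\le C/d_0$ during the $k$ extra steps. By Lemmas 4 and 6, returning increases $Z$ by at most $C_1A$.

We begin returning only when $t$ is so large that $\delta\theta^t\le d_0$ and $\theta^t\le1/2$. Then $Y_i\subset Y$. Indeed, the condition on $d\circ T^j$ holds for $j<t$ by construction and for $t\le j<R_i$ by Lemma 7. For $j\ge R_i$, Lemma 3 gives $d\circ T^j\ge\frac12\delta\theta^{j-R_i}\ge\delta\theta^j$.

Let $A_l,Z_l$ be the values just before the $l$-th return operation. Intervals with short images have total length at most $\varepsilon_0^qZ_l$. So, for $N_2$ large,
$$A_{l+1}\le(1-c_1)A_l+c_1\varepsilon_0^qZ_l,\qquad Z_{l+1}\le\tfrac14Z_l+2C_0A_l.$$
Thus $A_l+2c_1\varepsilon_0^qZ_l$ is multiplied at each stage by at most $\max(3/4,\,1-c_1/2)$. This proves the tail bound, and shows that the $Y_i$ exhaust $Y$ mod 0. ∎

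Define $F=h_i^{-1}\circ T^{R_i}$ on $Y_i$, with inverse branches $\psi_i$. Give $Y$ the metric $\vartheta^{\operatorname{sep}}$. Since $|\psi_i'|=H/(J_{R_i}\circ\psi_i)$, Lemmas 2 and 4 show that $F$ is Gibbs–Markov. Let $\nu=\varrho\,dz$ be its invariant probability.

For large $\min R_i$, Lemma 3 gives $T^R\gamma_x\subset\gamma_{Fx}$. So $\hat F=T^R$ acts on $\hat Y=\bigcup_{x\in Y}\gamma_x$ and contracts leaves. It therefore has a unique invariant probability $\hat\nu$ projecting to $\nu$, and $\hat\nu$ is ergodic. We claim that
$$\sum_{k\ge0}T^k_*\big(\hat\nu|_{\{R>k\}}\big)=\Big(\int R\,d\nu\Big)\,\mu. \tag{11}$$
Birkhoff averages of continuous functions are constant on leaves. On almost every leaf they converge to the integral against the normalised left side. These leaves cover a set of positive area by Lemma 4, so (11) follows from the ergodicity of $\mu$. In particular $\hat\nu\le C\mu$.

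## 6 Decay of correlations for the flow

The route from resolvent bounds to mixing is that of Pollicott [Pol85] and Dolgopyat [Dol98]; see also [AGY06, BBM19]. Interpreting the relevant phase as a symplectic area is the mechanism of [Liv04, BL12, BDL18]. Here we extract the cancellation by Plancherel's theorem, which is insensitive to the gaps of $Y$. Fourier methods were used for smooth contact flows by Tsujii [Tsu10].

### 6.1 Twisted transfer operators

For $y\in\gamma_x$ put
$$\chi(y)=\sum_{k\ge0}\big(r(T^ky)-r(T^kx)\big)=\int_x^y\alpha.$$
The integral is taken along the leaf, and the equality follows from (5). The function
$$\varphi=r_R+\chi\circ\hat F-\chi$$
is constant on leaves, so we regard it as a function on $Y$. For large $\min R_i$ we have $1\le\varphi\le CR$. The functions $\varphi\circ\psi_i$ are uniformly Lipschitz, by the argument used for $\log H$ in Lemma 4. By (11), the map
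$$\pi(y,t)=\Psi(y,t+\chi(y))$$
exhibits $(\Phi_t,\lambda)$ as a factor of the suspension of $(\hat F,\hat\nu)$ under $\varphi$.

For $\zeta\in\mathbb C$ with small real part and imaginary part $b$, put
$$\mathcal L_\zeta v=\sum_i|\psi_i'|\,(e^{-\zeta\varphi}v)\circ\psi_i,\qquad\mathcal L=\mathcal L_0.$$
By Proposition 2 this is an analytic family of operators on Lipschitz functions on $Y$. Write $\varphi_l=\sum_{j<l}\varphi\circ F^j$. For small $t\ge0$ the tail bound gives $\mathcal L(\varrho e^{t\varphi})\le(1+Ct)\varrho$. Hence, with $E=Ce^{C|\operatorname{Re}\zeta|l}$,
$$\mathcal L^l\big(e^{2|\operatorname{Re}\zeta|\varphi_l}\big)\le E.$$
Bounded distortion now gives
$$\|\mathcal L_\zeta^lv\|_\infty\le E\|v\|_\infty,\qquad\operatorname{Lip}(\mathcal L^l_\zeta v)\le E\big((1+|b|)\|v\|_\infty+\vartheta^l\operatorname{Lip}v\big), \tag{12}$$
$$\|\mathcal L^l|v|\,\|_\infty\le C\big(\|v\|_1+\vartheta^l\operatorname{Lip}v\big). \tag{13}$$
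For $|b|\ge2$ set $\|v\|_b=\|v\|_\infty+\operatorname{Lip}(v)/|b|$.

**Lemma 8.** *Let $l$ be the least integer with $\vartheta^l\le b^{-2}$. There is $c>0$ such that, for large $|b|$ and small $|\operatorname{Re}\zeta|$,*
$$\|\mathcal L_\zeta^lv\|_1\le E|b|^{-c}\|v\|_b.$$

*Proof.* Assume $b>0$ and $\|v\|_b=1$. We identify points of $W_0$ with their $z$ coordinates.

*Step 1: good intervals.* By Lemma 2, $\int_{W_0}J_k^{1/4}\,dz\le C^k(\sum_nn^{-3/2})^k$. Take $k=\lfloor c_2\log b\rfloor$ with $c_2$ small. Then the points with $J_k>b^{1/2}$ have total length at most $b^{-1/10}$.

Divide $W_0$ into intervals of length at most $\ell=b^{-1+\varepsilon}$, using $\mathcal O(1/\ell)$ of them. Here $\varepsilon<1/4$ is chosen below. Let $Q$ be the part of $Y$ in one interval. Call $Q$ *good* if it contains a point $x_Q$ with $J_k(x_Q)\le b^{1/2}$. By (12), the other sets $Q$ contribute at most $Eb^{-1/10}$ to the $L^1$ norm.

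Let $Q$ be good and $x\in Q$. Inductively, Lemma 2 gives $|T^jx-T^jx_Q|\le Cb^{-1/4}<\frac12\delta\theta^{2k}$ for $j\le k$, if $c_2$ is small. So $\operatorname{sep}(x_Q,x)$ and $k(x_Q,x)$ are both at least $k$. Write $\vartheta^k\le Cb^{-c_3}$, where $c_3\le1/2$ does not depend on $\varepsilon$, and take $\varepsilon=c_3/4$.

*Step 2: the phase is almost linear.* Let $\psi_\xi$ be an inverse branch of $F^l$. Then $h_\xi=\hat F^l\circ\psi_\xi$ is the holonomy from $Y$ to an unstable curve $W_\xi$. Consider the loop which runs from $x_Q$ to $x$ along $W_0$, then along $\gamma_x$ to $h_\xi x$, along $W_\xi$ to $h_\xi x_Q$, and back along $\gamma_{x_Q}$. By (5) and the definition of $\varphi$,
$$\varphi_l(\psi_\xi x)-\varphi_l(\psi_\xi x_Q)=\oint\alpha-\int_{x_Q}^x\alpha+\mathcal O(\Lambda^{-l}).$$
The second integral is along $W_0$ and does not depend on $\xi$. By Stokes' theorem, $\oint\alpha$ is $\pm3m$ times the signed area of the loop.

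Slice this area by the lines $e+s_+z=p$, and let $H_p$ be the Jacobian of the holonomy to such a line. Let $p_0$ be the value of $p$ on $W_0$, and $p_\xi$ its value at $h_\xi x_Q$. Replacing $W_\xi$ by the line $p=p_\xi$ changes the area by $\mathcal O(\ell^2)$. So (8) gives
$$\oint\alpha=\Gamma_\xi\,(x-x_Q)+\mathcal O(\ell b^{-c_3}),\qquad\Gamma_\xi=\pm3m\int_{p_0}^{p_\xi}H_p(x_Q)\,dp.$$
The sign does not depend on $\xi$. Since $H_p\asymp1$, the number $\Gamma_\xi$ is a bi-Lipschitz function of the position of $h_\xi x_Q$ on $\gamma_{x_Q}$.

*Step 3: the frequencies are spread out.* Put $w_\xi=|\psi_\xi'(x_Q)|$. We claim that for every interval $I$ of length $b^{-\varepsilon}$,
$$|Q|\sum_{\Gamma_\xi\in I}w_\xi\le C\ell b^{-\varepsilon}. \tag{14}$$
The left side is at most a constant times the $\hat\nu$-measure of the leaves over $\bigcup_{\Gamma_\xi\in I}\psi_\xi Q$. The map $\hat F^l$ sends these leaves into the $C\ell$-neighbourhood of an arc of $\gamma_{x_Q}$ of length $Cb^{-\varepsilon}$. Now (14) follows from the invariance of $\hat\nu$ and the bound $\hat\nu\le C\mu$.

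*Step 4: cancellation.* On $Q$, the functions $|\psi_\xi'|$ and $e^{-\operatorname{Re}\zeta\,\varphi_l\circ\psi_\xi}$ are constant up to a relative error $\mathcal O(b^{-c_3})$. The function $v\circ\psi_\xi$ is constant up to $\mathcal O(1/b)$. The error in Step 2, multiplied by $b$, is $\mathcal O(b^{-c_3/2})$. Hence, for $x\in Q$,
$$|\mathcal L^l_\zeta v(x)|\le\Big|\sum_\xi w_\xi c_\xi e^{-ib\Gamma_\xi(x-x_Q)}\Big|+Eb^{-c_3/2},\qquad\text{where}\quad\sum_\xi w_\xi|c_\xi|^2\le E.$$

Test the sum against a function $g$ supported on $Q$ with $|g|\le1$. Let $\hat g$ be its Fourier transform with origin $x_Q$. On an interval of length $1/\ell$ we have $\sup|\hat g|^2\le2\ell\int|\hat g|^2+2\ell^{-1}\int|\hat g'|^2$. Plancherel's theorem therefore gives
$$\sum_{j\in\mathbb Z}\ \sup_{[j/\ell,(j+1)/\ell]}|\hat g|^2\le C\ell|Q|.$$
Since $1/(b\ell)=b^{-\varepsilon}$, this and (14) yield
$$\sum_\xi w_\xi|\hat g(b\Gamma_\xi)|^2\le C\ell^2b^{-\varepsilon}.$$
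By the Cauchy–Schwarz inequality,
$$\int_Q|\mathcal L_\zeta^lv|\,dz\le E\big(\ell b^{-\varepsilon/2}+|Q|b^{-c_3/2}\big).$$
Summing over the $\mathcal O(1/\ell)$ good sets completes the proof. ∎

**Proposition 3.** *There is $a_1>0$ such that $(1-\mathcal L_\zeta)^{-1}$ is analytic on $|\operatorname{Re}\zeta|\le a_1$, except for a simple pole at $0$. For large $|b|$ it satisfies $\|(1-\mathcal L_\zeta)^{-1}\|_b\le|b|$.*

*Proof.* Let $l$ be as in Lemma 8, let $\|v\|_b=1$, and put $v_j=\mathcal L_\zeta^{jl}v$. The Cauchy–Schwarz inequality, (12), (13) and Lemma 8 give
$$\|v_2\|_\infty^2\le E\,\|v_1\|_\infty\|\mathcal L^l|v_1|\,\|_\infty\le CE^3|b|^{-c}.$$
A further use of (12) gives $\|v_3\|_b\le CE^3|b|^{-c/2}$. As $E\le C|b|^{Ca_1}$, this is at most $1/2$ for small $a_1$ and large $|b|$. The Neumann series then gives the stated bound.

For any real $b$, the estimates (12) and (13) imply that $\mathcal L_{ib}$ has essential spectral radius less than 1. Suppose that $b\ne0$ and $\mathcal L_{ib}v=v\ne0$. Then $|v|\le\mathcal L|v|$, so $|v|$ is a multiple of $\varrho$. Equality in the triangle inequality shows that $v_*=v/|v|$ satisfies $v_*\circ F=e^{-ib\varphi}v_*$. Hence $\varrho v_*^j$ is fixed by $\mathcal L_{ijb}$ for every integer $j$. This contradicts the previous paragraph for large $j$.

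At $\zeta=0$ the eigenvalue 1 is simple, and its derivative in $\zeta$ is $-\int\varphi\,d\nu\ne0$. The proposition follows by compactness, after decreasing $a_1$. ∎

### 6.2 Proof of Theorem 1

Assume $\|f\|_{C^\eta},\|g\|_{C^\eta}\le1$. Let $\operatorname{osc}_\varepsilon f(x,t)$ be the oscillation of $f\circ\Psi$ on the $\varepsilon$-ball about $(x,t)$ in $M\times\mathbb R$.

**Lemma 9.** *We have $\int_M\int_0^{r(x)}\operatorname{osc}_\varepsilon f\,dt\,d\mu\le C\varepsilon^c$.*

*Proof.* Since $|\bar v|\le1$ and $r\asymp1$, the state $\Psi(x,t)$ is reached from $x$ within a bounded number $j_0$ of ball collisions, forwards or backwards.

Exclude those $x$ for which some $T^jx$ with $|j|\le j_0+1$ has $d<\varepsilon'$ or is within $\varepsilon'$ of $\partial M$. Also exclude states within time $\varepsilon'$ of a collision. The mean collision rate is finite, because $\mu(n>N)\le CN^{-3}$. So the excluded set has measure $\mathcal O(\varepsilon'^c)$.

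At the remaining points, $u$ and $z$ are at least $\varepsilon'$ along the relevant iterates. By (2) and (3), there is a constant $A$ such that the sequence of collisions is constant on a ball of radius $\varepsilon'^A$, and $\Psi$ has Lipschitz constant $C\varepsilon'^{-A}$ there. Take $\varepsilon'$ to be a small power of $\varepsilon$. ∎

*Reduction to the quotient.* Fix $t_1\ge1$ and put $j=\lceil C't_1\rceil$, with $C'$ large. Group the points $x\in Y$ according to their branch $Y_i$ and the first $j$ symbols of $Fx$. Choose a representative $x^*$ in each group, and set
$$\bar f(x,t)=f\big(\Psi(x^*,t+t_1)\big).$$

Let $y\in\gamma_x$ and $0\le t<\varphi(x)$. Write $\pi(y,t+t_1)=\Psi(T^ky,t')$ with $0\le t'<r(T^ky)$. Then $ct_1-C\le k\le R(x)+Ct_1$. By Lemmas 2 and 3 and the definition of $\chi$,
$$\Psi(x^*,t+t_1)=\Psi(T^kx^*,t''),\qquad|T^kx^*-T^ky|+|t''-t'|\le Ce^{-ct_1}.$$
By Lemma 9 and invariance, $\bar f$ approximates $f\circ\Phi_{t_1}\circ\pi$ in $L^1$ to within $Ce^{-ct_1}$. Define $\bar g$ in the same way.

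Let $\bar C(t)$ be the integral of $\bar f$ times the time-$t$ translate of $\bar g$, for the suspension of $(F,\nu)$ under $\varphi$. Then, uniformly in $t\ge0$,
$$C_t(f,g)=\bar C(t)-\int\bar f\int\bar g+\mathcal O(e^{-ct_1}). \tag{15}$$

*The Laplace transform.* Put
$$f_\zeta=\int_0^\varphi e^{-\zeta(\varphi-t)}\bar f(\cdot,t)\,dt,\qquad g_\zeta=\int_0^\varphi e^{-\zeta t}\bar g(\cdot,t)\,dt.$$
Splitting according to the number of returns gives, for $\operatorname{Re}\zeta>0$,
$$\Big(\int\varphi\,d\nu\Big)\int_0^\infty e^{-\zeta t}\bar C(t)\,dt=I_0(\zeta)+\int_Yg_\zeta\,(1-\mathcal L_\zeta)^{-1}\mathcal L(\varrho f_\zeta)\,dz.$$
The term $I_0$ accounts for orbits with no return. Since $\varphi$ has exponential tails, $I_0$ is analytic and bounded on $|\operatorname{Re}\zeta|\le a_1$ for small $a_1$, and $\|g_\zeta\|_1\le C$ there. The Lipschitz norm of $\mathcal L(\varrho f_\zeta)$ is at most $C(1+|b|)\vartheta^{-j}$.

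By Proposition 3, the transform extends to this strip, with a bound $C\vartheta^{-j}(1+|b|)^3$ away from the origin. Its only pole is simple and lies at $0$. The residue there is $\int\bar f\int\bar g$, by ergodicity.

*Conclusion.* Let $\phi_\varepsilon$ be a smooth mollifier supported in $[-\varepsilon,\varepsilon]$. Its Laplace transform decays faster than any power of $\varepsilon|b|$ on the strip. Moving the inversion contour to $\operatorname{Re}\zeta=-a_1$ gives, for $t\ge1$,
$$\Big|\bar C*\phi_\varepsilon(t)-\int\bar f\int\bar g\Big|\le C\vartheta^{-j}\varepsilon^{-4}e^{-a_1t}.$$
By Lemma 9, mollifying $C_t(f,g)$ changes it by $\mathcal O(\varepsilon^c)$. Combining this with (15),
$$|C_t(f,g)|\le C\big(e^{-ct_1}+\varepsilon^c+\vartheta^{-j}\varepsilon^{-4}e^{-a_1t}\big).$$
Take $\varepsilon=e^{-t_1}$, and let $t_1$ be a sufficiently small multiple of $t$. ∎

## 7 Decay of correlations for the floor map

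The floor collisions which follow $(e,z)\in M$ have outgoing velocities $(u,\,z-(2k-1)u)$, for $1\le k\le n$. Thus $P$ is the discrete suspension of $T$ with height $n$. Proposition 2 gives a tower for $P$ with return time
$$\tau=\sum_{k<R}n\circ T^k.$$
For two points with the same symbol, (4) shows that the corresponding velocities differ by at most $C(|\Delta z|+|\Delta w|)$. The contraction hypotheses of Theorem 4 therefore follow from Lemmas 2 and 3, and the hypothesis on the measure follows from (11). It remains to estimate the tail of $\tau$. To avoid logarithms we show that two long series of bounces rarely occur close together, as in [SV07, CZ08].

**Lemma 10.** *Uniformly in $k\ge1$, we have $\mu(n>N,\ n\circ T^k>N)\le CN^{-3-q}$.*

*Proof.* On $M\cap\Pi_j$ we have $u\asymp1/j$, and both $z$ and $w$ are within $C/j$ of $(1-m)^{-1/2}$. So this set is covered by straight curves $W\subset\Pi_j$ whose parameter $p$ ranges over an interval of length $C/j$. Each satisfies $|TW|\le C/j$.

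A point with $n>N$ has $e\le CN^{-2}$. It therefore lies within $CN^{-2}$ of an end of any unstable curve through it. Applying (9) to $TW$ and pulling back gives
$$|\{x\in W:n(T^kx)>N\}|\le Cj^{-2}N^{-2q}j^{-(1-q)}.$$
Integrating in $p$ and summing over $j>N$ gives $CN^{-2q}\sum_{j>N}j^{-4+q}\le CN^{-3-q}$. ∎

*Proof of Theorem 2.* Choose $A$ so that $\nu(R>A\log N)\le CN^{-3}$, and put $N'=N/(2A\log N)$. Suppose $\tau>N$ and $R\le A\log N$. Then either one of the first $R$ symbols exceeds $N/2$, or two of them exceed $N'$. By (11) and Lemma 10,
$$\nu(\tau>N)\le CN^{-3}+C\mu(n>N/2)+C(\log N)(N')^{-3-q}=\mathcal O(N^{-3}).$$
Theorems 3 and 4 now give the result. ∎

## 8 Final remarks

The exponent $q<1$ plays a different role here from the one it has in [MSW23]. There it allows summation over the pieces near an accumulation point. Here those pieces are harmless, since $\sum n^{-2}$ converges. The difficulty comes from orbits which repeatedly pass close to a triple collision.

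For dispersing billiards with corners, De Simoi and Tóth [DT14] control the analogous branching by counting sectors, and treat strongly expanded pieces separately, as we do. Their count does not transfer directly. For large $n$, the slope of $\mathcal S_n$ lies between the stable slopes on its two sides, so both halves of a cut sector may be cut again. Lemma 5 permits this. It shows that a definite fraction of the length is spared at each cut, which suffices when $q$ is small.

The different rates in Theorems 1 and 2 reflect the choice of clock. A long series of small bounces takes many iterates of $P$, but only a bounded time. We have not proved a lower bound matching Theorem 2, and our constants are not uniform as $m$ approaches $1/2$ or $1$. Lemma 5 relies on the ordering of points along a curve, so rates of mixing for three or more balls would need a further idea.
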